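\documentclass[11pt]{amsart}

\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{hyperref}

\numberwithin{equation}{section}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\R}{\mathbb R}
\newcommand{\Tc}{\Theta_c}
\newcommand{\cP}{\mathcal P}

\title[Sharp gradient estimates without regularity of the phase]{Sharp gradient estimates for the Lagrangian mean curvature equation without regularity of the phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
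For $n\ge3$, we prove an interior gradient estimate for the Lagrangian mean curvature equation
\[
 \sum_{i=1}^n\arctan\lambda_i(D^2u)=\theta(x),\qquad \theta\ge (n-2)\pi/2,
\]
that needs no regularity of $\theta$, not even continuity. It holds whenever $\osc\theta<\pi$, and the bound is optimal. For a phase with Lipschitz constant $K$, the optimal bound is $C(1+K)^{1/(n-1)}\osc u$. In dimension two we obtain an estimate for every continuous phase, with no restriction on its sign.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns interior gradient bounds for the Lagrangian mean curvature equation
\begin{equation}\label{eq:phase}
\cP(D^2u):=\sum_{i=1}^n\arctan\lambda_i(D^2u)=\theta(x),
\end{equation}
where $\lambda_1\ge\dots\ge\lambda_n$ are the eigenvalues of the Hessian. Balls $B_r\subset\R^n$ are centered at the origin, and $\Tc=(n-2)\pi/2$ is the critical phase. The positive critical and supercritical phases fill the interval $[\Tc,n\pi/2)$, which has length $\pi$. We ask what must be assumed about $\theta$ in this range for the oscillation of $u$ to control its gradient.

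For constant $\theta\ge\Tc$, the gradient estimate is due to Warren--Yuan \cite{WY}. Fan--Li--Wang \cite{FLW} showed that it fails at every constant subcritical phase. For variable $\theta\ge\Tc$, Bhattacharya--Mooney--Shankar \cite{BMS} proved a bound quadratic in $\osc u$ when $\theta\in C^2$. Chen--Zhou--Zhu \cite[Theorem 1.1]{CZZ} reduced the hypothesis to $\theta\in C^{0,1}$ for $n\ge3$, with a constant $C(n,\osc u,\Lip\theta)$ produced by Moser iteration. To our knowledge this is the strongest earlier result for general phases attaining $\Tc$. These proofs differentiate the equation. We show that no regularity of the phase is needed, and we find the optimal bound.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $0<\delta<\pi$. Let $\theta:B_4\to[\Tc,n\pi/2)$ be any function with
\[
\osc_{B_4}\theta\le\pi-\delta .
\]
If $u\in C^0(B_4)$ is a viscosity solution of \eqref{eq:phase} and $M:=\osc_{B_4}u<\infty$, then
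\begin{equation}\label{eq:main}
\Lip_{B_1}u\le C\bigl(M+M^{1-1/n}\delta^{-1/n}\bigr).
\end{equation}
The constant $C$ is absolute; it does not even depend on $n$.
\end{theorem}

The proof uses only the viscosity inequalities $\inf\theta\le\cP(D^2u)\le\sup\theta$, so the convention adopted for discontinuous phases does not matter. A continuous phase has small oscillation on small balls. This gives the next estimate, whose case $\alpha=1$ is the optimal form of \cite[Theorem 1.1]{CZZ}.

\begin{corollary}\label{cor:holder}
Let $n\ge3$ and $0<\alpha\le1$. Suppose that $\Tc\le\theta<n\pi/2$ and $[\theta]_{C^{0,\alpha}(B_4)}\le K$. Every viscosity solution $u\in C^0(B_4)$ of \eqref{eq:phase} with $M=\osc_{B_4}u<\infty$ satisfies
\begin{equation}\label{eq:holder-phase}
\Lip_{B_1}u\le CM(1+K)^{\frac1{\alpha(n-1)}},
\end{equation}
where $C$ is absolute.
\end{corollary}

For $M\ge M_0(n)$, smooth solutions attain \eqref{eq:main} and \eqref{eq:holder-phase} up to a factor depending only on $n$ and $\alpha$; see Proposition~\ref{prop:sharp}. In particular, Theorem~\ref{thm:main} is false for $\delta=0$. For $C^2$ solutions the phase may also go below $\Tc$ by an amount of order $1/M$; see Proposition~\ref{prop:sub}.

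In dimension two the critical phase is zero, and $\theta$ can pass through it from the positive range to the negative one. Bhattacharya--Shankar--Wall \cite{BSW} obtained estimates in this situation when $D\theta$ vanishes on $\{\theta=0\}$. We need only continuity.

\begin{theorem}\label{thm:plane}
Let $n=2$ and let $\theta:B_4\to(-\pi,\pi)$ have modulus of continuity $\omega$. Every viscosity solution $u\in C^0(B_4)$ of \eqref{eq:phase} with $M=\osc_{B_4}u<\infty$ satisfies $\Lip_{B_1}u\le C(M,\omega)$.
\end{theorem}

We do not determine the optimal constant in Theorem~\ref{thm:plane}. Together, the two theorems give the following regularity result.

\begin{corollary}\label{cor:regularity}
Let $n\ge2$ and let $\theta$ be continuous in $B_4$, with $\Tc\le|\theta|<n\pi/2$. Then every continuous viscosity solution of \eqref{eq:phase} is locally Lipschitz in $B_4$.
\end{corollary}

The conclusion cannot be improved to $C^1$, even if $\theta\in C^{0,\alpha}$ with $\alpha<1$; see Section~5. By contrast, for $n\ge3$ Lipschitz phases give $C^2$ solutions \cite[Corollary 1.3]{CZZ}, through the Hessian estimate of Ding \cite{Ding}.

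Here is the idea of the proof. If $\theta$ stays above $\Tc+\delta/2$, then $u$ is semiconvex and the estimate is elementary. Otherwise $\theta$ stays below $n\pi/2-\delta/2$, and we use two consequences of the equation:
\[
\lambda_{n-1}+\lambda_n\ge0,\qquad \lambda_n\le A,
\]
where $A=2n/\delta$. These two inequalities already imply a Lipschitz bound (Corollary~\ref{cor:twoconvex}).

To see why, tilt the graph by a slope $p$ and let $m(p)$ be the mountain pass level of $u-p\cdot x$ between two points. The first inequality excludes critical points of index two or more, so there is no alternative route around a pass. As a result $m$ is semiconvex, and $D^2m$ equals $-(D^2u)^{-1}$ evaluated at the pass. A saddle with large gradient borders a basin of positive depth. We maximize a penalized depth jointly over the slope and the point of the basin. At the maximum, all eigenvalues of $D^2u$ must be large and positive, which contradicts the second inequality.

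Several ingredients are classical. Mountain pass levels go back to Ambrosetti--Rabinowitz \cite{AR}, and minimax values are used to select a branch of a multivalued generating function in Chaperon's work \cite{Chaperon}. We pass from an index bound to the topology of sublevel sets as in Andreotti--Frankel \cite{AF}. The concave test function in Section~3 follows Ishii--Lions \cite{IL}, and the H\"older estimate in Section~4 is that of Trudinger--Wang \cite{TW}. Mooney \cite{Mooney} earlier found an obstruction to homogeneous counterexamples to the gradient estimate. For $k$-Hessian equations, gradient estimates with rough data were recently obtained in \cite{He,LMZ}; we do not use them.

Section~2 computes the Hessian of the mountain pass level. Section~3 derives a gradient estimate from a bound on the smallest eigenvalue. Section~4 proves the results stated above, and Section~5 contains the examples.

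\section{The Hessian of a mountain pass level}

Let $n\ge2$. We call $U\in C^{1,1}_{\mathrm{loc}}(\R^n)$ \emph{admissible} if
\[
\liminf_{|x|\to\infty}\frac{x\cdot DU(x)}{|x|^2}>0
\qquad\text{and}\qquad
\essinf_{\R^n}\lambda_{n-1}(D^2U)>0 .
\]
For $p\in\R^n$, put $U_p(x)=U(x)-p\cdot x$. This function is again admissible. Its sublevel sets and its set of critical points are compact. A critical point is \emph{nondegenerate} if the gradient is differentiable there with invertible derivative. It is a \emph{saddle} if, in addition, the Hessian has exactly one negative eigenvalue.

Let $N$ be a null set containing all points where $DU$ is not differentiable or $\lambda_{n-1}(D^2U)\le0$. Since $DU$ is locally Lipschitz, it maps $N$ to a null set. By the area formula, it also maps $\{\det D^2U=0\}$ to a null set. We call $p$ \emph{generic} if it lies in neither image. For generic $p$, the function $U_p$ has finitely many critical points. They lie outside $N$, and each is a nondegenerate local minimum or a saddle.

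The first lemma says that the two sides of a saddle cannot be joined below its level.

\begin{lemma}\label{lem:separation}
Let $v$ be admissible, let $x_0$ be a saddle of $v$, and suppose that $D^2v(x_0)e\cdot e<0$. For all small $t>0$, the points $x_0+te$ and $x_0-te$ lie in different components of $\{v<v(x_0)\}$.
\end{lemma}

\begin{proof}
We first show that every closed curve $\gamma$ in a set $\{v<s\}$ is null-homologous in that set. Take a small generic $q$. At a critical point $x_i$ of $v_q$, let $R_i$ be the difference between $v_q$ and its quadratic Taylor polynomial. Then $R_i=o(|x-x_i|^2)$ and $DR_i=o(|x-x_i|)$. Subtract $\chi((x-x_i)/\varepsilon)R_i$ from $v_q$, where $\chi\in C_c^\infty(B_2)$ equals one on $B_1$. For small $\varepsilon$ this creates no new critical point, and it makes the function quadratic near $x_i$. Away from the points $x_i$, smooth the result in the fine $C^1$ topology.

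We obtain a smooth proper Morse function $f$, as close to $v_q$ in $L^\infty(\R^n)$ as we wish, with finitely many critical points, all of index zero or one. If $q$ and $f-v_q$ are small enough, then
\[
\gamma\subset\{f\le s'\}\subset\{v<s\}
\]
for some regular value $s'$ of $f$. By Morse theory \cite[Section 3]{Milnor}, $\R^n$ is obtained from $\{f\le s'\}$, up to homotopy, by attaching cells of dimension at most one. Hence $H_2(\R^n,\{f\le s'\})=0$, and so $H_1(\{f\le s'\})=0$. This proves the assertion.

Now assume $x_0=0$ and $v(0)=0$. Let $\Sigma$ be a small closed disc centered at $0$ in the hyperplane spanned by the positive eigenvectors of $D^2v(0)$. Then $v>0$ on $\Sigma\setminus\{0\}$, and $s:=\min_{\partial\Sigma}v>0$. The vector $e$ is transverse to $\Sigma$. For small $t$, we have $v<0$ on the segment $[-te,te]$ except at $0$.

Suppose that a path in $\{v<0\}$ joins $te$ to $-te$. Together with the segment, it forms a closed curve in $\{v<s\}$ that meets $\Sigma$ exactly once, transversally. This curve has linking number $\pm1$ with $\partial\Sigma$. (When $n=2$, its winding numbers about the two points of $\partial\Sigma$ differ.) It is therefore not null-homologous in $\{v<s\}\subset\R^n\setminus\partial\Sigma$, a contradiction.
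\end{proof}

For an admissible $U$ and points $a,b\in\R^n$, define
\[
m(p;a,b)=\inf_\gamma\max_\gamma U_p,
\]
where $\gamma$ runs over continuous paths from $a$ to $b$. For bounded $(p,a,b)$, the paths may be confined to a fixed ball. Hence $m$ is continuous. Moreover, if $m(p;a,b)>U_p(a)$, then
\begin{equation}\label{eq:locally-constant}
m(p';a',b)=m(p';a,b)\quad\text{for all $(p',a')$ near $(p,a)$},
\end{equation}
because $U_{p'}<m(p';a,b)$ on the segment from $a'$ to $a$.

\begin{lemma}\label{lem:hessian}
Let $U$ be admissible, let $N$ be a null set, and write $m(p)=m(p;a,b)$. Then $m$ is locally semiconvex on the open set
\[
\mathcal O=\bigl\{p:\ m(p)>\max\{U_p(a),U_p(b)\}\bigr\}.
\]
For almost every $p\in\mathcal O$, the function $m$ has a second order Taylor expansion at $p$, and there is a saddle $x\notin N$ of $U_p$ with
\begin{equation}\label{eq:inverse}
D^2m(p)=-\bigl(D^2U(x)\bigr)^{-1}.
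\end{equation}
\end{lemma}

\begin{proof}
Fix $c>0$ such that $U-c|x|^2$ is admissible. Enlarge $N$ so that $DU$ is differentiable and $\lambda_{n-1}(D^2U)>2c$ outside $N$. Let $p\in\mathcal O$ be generic, and put $v=U_p$, $\mu=m(p)$ and $Z=\{v\le\mu\}$.

The points $a$ and $b$ lie in different components of the open set $\{v<\mu\}$. They lie in the same component of $Z$, since a nested intersection of compact connected sets is connected. Each component of $\{v<\mu\}$ contains a local minimum of $v$, so there are finitely many components.

Consider a point $x$ with $v(x)=\mu$. If $x$ is regular, it lies in the closure of exactly one component. If $x$ is a local minimum, it is isolated in $Z$. If $x$ is a saddle, choose affine coordinates $(\xi,t)\in\R^{n-1}\times\R$ centered at $x$ in which
\[
v-\mu=|\xi|^2-t^2+o(|\xi|^2+t^2),\qquad \partial_tv=-2t+o(|\xi|+|t|).
\]
A nearby point with $v<\mu$ satisfies $|t|\ge|\xi|/2$, so $v$ decreases when we increase $|t|$. Once $|t|\ge2|\xi|$, we can move straight to the $t$-axis within $\{v<\mu\}$. Thus the only components whose closures contain $x$ are those containing the two halves of the $t$-axis near $x$.

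It follows that $Z$ is the union of the closures of the components and finitely many isolated points. Hence there are distinct components $W_0,\dots,W_k$, with $k\ge1$, such that $a\in W_0$, $b\in W_k$, and consecutive closures meet. Choose $x=x(p)\in\overline W_0\cap\overline W_1$. This point is a saddle, and it lies in no other closure. The sets
\[
W_0\qquad\text{and}\qquad W_1\cup\overline W_2\cup\dots\cup\overline W_k
\]
are connected subsets of $Z\setminus\{x\}$. They contain opposite halves of the $t$-axis near $x$.

Let $\tilde v(z)=v(z)-c|z-x|^2$. This function is admissible, $x$ is a saddle of it, and $\tilde v<\mu$ on $Z\setminus\{x\}$. By Lemma~\ref{lem:separation}, $a$ and $b$ lie in different components of $\{\tilde v<\mu\}$. Every path from $a$ to $b$ therefore contains a point $z$ with $U_p(z)\ge\mu+c|z-x|^2$. At that point, for every $q\in\R^n$,
\[
U_q(z)\ge\mu-x\cdot(q-p)+c|z-x|^2-(z-x)\cdot(q-p).
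\]
Completing the square, we obtain
\begin{equation}\label{eq:support}
m(q)\ge m(p)-x(p)\cdot(q-p)-\frac{|q-p|^2}{4c}\qquad\text{for all }q\in\R^n .
\end{equation}

Thus the continuous function $m(q)+|q|^2/(4c)$ has a supporting affine function at a dense set of points of $\mathcal O$. It is therefore convex on every ball in $\mathcal O$. By Alexandrov's theorem in the form \cite[Theorem 14.25]{Villani}, at almost every point a convex function has a second order expansion, and its subdifferential has the corresponding first order expansion. By \eqref{eq:support}, for almost every generic $p\in\mathcal O$,
\[
x(q)=x(p)-D^2m(p)(q-p)+o(|q-p|)
\]
as $q\to p$ through generic values. Substituting this into $DU(x(q))=q$ gives $D^2U(x(p))D^2m(p)=-I$.
\end{proof}

\section{The gradient estimate under a bound on the smallest eigenvalue}

Differential inequalities for continuous functions are understood in the viscosity sense. Lower bounds are imposed on $C^2$ functions touching from above, and upper bounds on those touching from below. From now on $C$ denotes an absolute constant.

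We use two standard tools from \cite[Appendix]{CIL}. First, for $u\in C^0(B_4)$ let
\[
u^\varepsilon(x)=\max_{|z|\le7/2}\Bigl\{u(z)-\frac{|x-z|^2}{2\varepsilon}\Bigr\},\qquad u_\varepsilon=-(-u)^\varepsilon .
\]
Then $u^\varepsilon+|x|^2/(2\varepsilon)$ is convex, and $u^\varepsilon\to u$ uniformly on $\overline B_{7/2}$. If $\varepsilon$ is small and $u^\varepsilon$ has a second order expansion at a point of $B_{10/3}$, then its gradient and Hessian there are those of a function touching $u$ from above at a point of $B_{7/2}$.

The second tool is Jensen's lemma. In every neighborhood of a strict local maximum of a semiconvex function, the local maximum points of its small linear perturbations form a set of positive measure.

\begin{proposition}\label{prop:core}
Let $n\ge2$, $M>0$, $A\ge0$, $L_0\ge0$, and $\Lambda=100(A+M)$. Let $u\in C^0(B_4)$ satisfy $\osc_{B_4}u\le M$ and $\lambda_n(D^2u)\le A$. Suppose that $u$ is the uniform limit on $\overline B_3$ of admissible functions $U$ such that, almost everywhere in $\R^n$,
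\begin{equation}\label{eq:structure}
|DU|>L_0\ \text{ and }\ \lambda_n(D^2U)\le-\Lambda
\quad\Longrightarrow\quad\lambda_{n-1}(D^2U)\ge\Lambda/2 .
\end{equation}
Then
\[
\Lip_{B_1}u\le C\bigl(L_0+M+\sqrt{AM}\bigr).
\]
\end{proposition}

\begin{proof}
Put $\rho=\sqrt{8M\Lambda}$ and $L=L_0+20\rho$, so that $\rho\ge M$. We claim the following: if $\phi\in C^2$ touches $u$ from above at $x_0\in B_2$ and $\lambda_n(D^2\phi(x_0))<0$, then $|D\phi(x_0)|\le L$.

The proposition follows from this claim. Indeed, for $z\in B_1$ let
\[
\phi(x)=u(z)+L\bigl(4|x-z|-|x-z|^2\bigr)\quad\text{on }\overline B_1(z).
\]
Then $u\le\phi$ at $z$ and on $\partial B_1(z)$. At all other points, $|D\phi|>L$ and the radial second derivative of $\phi$ is negative. By the claim, $u-\phi$ has no positive maximum. Thus $u(x)-u(z)\le4L|x-z|$ for $|x-z|\le1$, and $\Lip_{B_1}u\le4L$.

To prove the claim, suppose that $|D\phi(x_0)|>L$.

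\smallskip
\emph{Step 1. A basin of positive depth.}
Adding $|x-x_0|^4$ to $\phi$, we can choose $r,\sigma>0$ and a unit vector $e$ with the following properties. The ball $\overline B_{2r}(x_0)$ lies in $B_2$, we have $\phi_{ee}\le-2\sigma$ on it, and $u-\phi$ attains its maximum over it only at $x_0$.

Let $U_j\to u$ be the admissible approximations. Choose $q_j\to0$, and let $x_j$ maximize $U_j-\phi-q_j\cdot x$ over $\overline B_{2r}(x_0)$. Then $x_j\to x_0$. For large $j$,
\[
p_j:=DU_j(x_j)=D\phi(x_j)+q_j\longrightarrow D\phi(x_0).
\]
The Lipschitz map $DU_j-D\phi$ sends null sets to null sets. We may therefore choose $q_j$ so that $DU_j$ is differentiable at $x_j$ and $\lambda_{n-1}(D^2U_j(x_j))>0$. For large $j$, the function $v_j=U_j-p_j\cdot x$ satisfies
\begin{equation}\label{eq:descent}
v_j(x_j+te)\le v_j(x_j)-\sigma t^2\qquad\text{for }|t|\le r .
\end{equation}
Hence $x_j$ is a saddle of $v_j$. By Lemma~\ref{lem:separation} and \eqref{eq:descent}, the points $x_j\pm re$ lie in different components of $\{v_j<v_j(x_j)\}$.

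The number $d=\sigma r^2$ does not depend on $j$. Let $\eta=\min\{d,M\}/8$. Fix $j$ so large that $|p_j|>L$ and $|U_j-u|\le\eta$ on $\overline B_3$. Write $U=U_j$ and $p_0=p_j$, and let $m$ be the mountain pass level of $U$. Put $b=3p_0/|p_0|$. At least one of the points $x_j\pm re$ cannot be joined to $b$ within $\{v_j<v_j(x_j)\}$. Call it $y_0$. Then $y_0\in B_2$ and
\begin{equation}\label{eq:depth}
m(p_0;y_0,b)\ge v_j(x_j)\ge U_{p_0}(y_0)+d .
\end{equation}

\smallskip
\emph{Step 2. Maximizing the depth.}
Let $w=u_\varepsilon$, with $\varepsilon$ so small that $|w-u|\le\eta$ on $\overline B_3$ and $\lambda_n(D^2w)\le A$ almost everywhere in $B_3$. The function $w$ is semiconcave. On $Q=\overline B_\rho(p_0)\times\overline B_{1/2}(y_0)$, define
\[
G(p,y)=m(p;y,b)+p\cdot y-w(y).
\]
By \eqref{eq:depth}, $G(p_0,y_0)\ge d-2\eta>2\eta$.

For $(p,y)\in Q$ we have $|y|\le5/2$, and so
\[
p\cdot(b-y)\ge\tfrac12|p_0|-6\rho\ge2M .
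\]
Since $\osc_{\overline B_3}U\le M+2\eta<2M$, this gives $U_p(b)<U_p(y)$. It also shows that $p\cdot x\ge p\cdot y$ on the segment from $y$ to $b$. Using this segment as a path, we find
\[
G(p,y)\le\max_{\overline B_3}U-w(y)\le2M .
\]
Because $\rho^2=8M\Lambda$, the continuous function
\[
\Phi(p,y)=G(p,y)-\frac{|p-p_0|^2}{4\Lambda}-8M|y-y_0|^2
\]
is nonpositive on $\partial Q$. It therefore attains its maximum at an interior point $(\bar p,\bar y)$, where $G(\bar p,\bar y)>2\eta$. Consequently,
\[
m(\bar p;\bar y,b)>U_{\bar p}(\bar y)>U_{\bar p}(b).
\]
By \eqref{eq:locally-constant}, near $(\bar p,\bar y)$ we have $m(p;y,b)=m(p):=m(p;\bar y,b)$. Lemma~\ref{lem:hessian} applies to $m(p)$ near $\bar p$. We take $N$ to contain the points where \eqref{eq:structure} fails.

\smallskip
\emph{Step 3. The second order condition.}
The function
\[
\Phi(p,y)-\frac{|p-\bar p|^2}{4\Lambda}-8M|y-\bar y|^2
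\]
is semiconvex near $(\bar p,\bar y)$ and has a strict maximum there. By Jensen's lemma, a linear perturbation of it has a local maximum at a nearby point $(p,y)\in Q$ with two further properties. First, $Y=D^2w(y)$ exists and $\lambda_n(Y)\le A$. Second, $X=D^2m(p)$ exists and equals $-H^{-1}$, where $H=D^2U(x)$ at a saddle $x\notin N$ of $U_p$. The second order condition at $(p,y)$ reads
\begin{equation}\label{eq:second-order}
X\xi\cdot\xi+2\xi\cdot\zeta-Y\zeta\cdot\zeta\le\frac{|\xi|^2}{\Lambda}+32M|\zeta|^2
\qquad\text{for all }\xi,\zeta\in\R^n .
\end{equation}

Taking $\zeta=0$ gives $X\le I/\Lambda$. Since $\lambda_n(H)<0$, this forces $\lambda_n(H)\le-\Lambda$. Also $|DU(x)|=|p|>L-\rho>L_0$. By \eqref{eq:structure}, $\lambda_{n-1}(H)\ge\Lambda/2$, and hence $X\ge-2I/\Lambda$.

Now let $\zeta$ be a unit eigenvector for $\lambda_n(Y)$, and take $\xi=\Lambda\zeta/3$ in \eqref{eq:second-order}. We obtain
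\[
-\frac{2\Lambda}9+\frac{2\Lambda}3-A\le\frac\Lambda9+32M .
\]
Thus $\Lambda\le3A+96M$, which contradicts the definition of $\Lambda$.
\end{proof}

To construct admissible functions, fix $\chi\in C_c^\infty(B_4)$ equal to one on $B_{13/4}$. For $f\in C^2(B_4)$, put
\[
Ef=\chi f+k(|x|^2-9)_+^3,
\]
with $k$ large depending on $f$. Then $Ef\in C^2(\R^n)$ satisfies the growth condition in the definition of admissibility, and
\begin{equation}\label{eq:extension}
Ef=f\ \text{ on }\overline B_3,\qquad D^2Ef\ge D^2f\ \text{ in }B_{13/4},\qquad D^2Ef\ge I\ \text{ outside }B_{13/4}.
\end{equation}

\begin{corollary}\label{cor:twoconvex}
Let $n\ge2$ and $A\ge0$. Suppose that $u\in C^0(B_4)$ satisfies $\osc_{B_4}u\le M$ and
\[
\lambda_{n-1}(D^2u)+\lambda_n(D^2u)\ge0,\qquad\lambda_n(D^2u)\le A .
\]
Then $\Lip_{B_1}u\le C(M+\sqrt{AM})$.
\end{corollary}

\begin{proof}
The first inequality says that the Hessian has nonnegative trace on every $2$-plane. For small $\varepsilon$, it holds for $u^\varepsilon$ almost everywhere in $B_{10/3}$. Since $u^\varepsilon$ is semiconvex, the singular part of its Hessian is nonnegative. The trace on each fixed $2$-plane is therefore nonnegative as a distribution.

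Mollifying, we obtain smooth functions $u_j$ that converge uniformly to $u$ on $\overline B_3$ and satisfy the first inequality in $B_{13/4}$. By \eqref{eq:extension}, $U_j=E(u_j+|x|^2/j)$ satisfies $\lambda_{n-1}+\lambda_n\ge1/j$ in $\R^n$. Hence $U_j$ is admissible and satisfies \eqref{eq:structure} with $L_0=0$. Proposition~\ref{prop:core} now applies.
\end{proof}

\section{Proof of the main theorems and interior regularity}

We use $\arccot t=\pi/2-\arctan t\in(0,\pi)$, so that $\cP(H)=n\pi/2-\sum_i\arccot\lambda_i(H)$. For a symmetric matrix $H$ and $0<\delta<\pi$, this gives
\begin{align}
\cP(H)\ge\Tc&\ \Longrightarrow\ \lambda_{n-1}+\lambda_n\ge0,\label{eq:alg1}\\
\cP(H)\ge\Tc+\delta&\ \Longrightarrow\ \lambda_n\ge-\cot\delta,\label{eq:alg2}\\
\cP(H)\le n\pi/2-\delta&\ \Longrightarrow\ \lambda_n\le\cot(\delta/n).\label{eq:alg3}
\end{align}
For $\Lambda\ge2$ we also have
\begin{equation}\label{eq:alg4}
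\cP(H)\ge\Tc-\frac1{2\Lambda}\ \text{ and }\ \lambda_n\le-\Lambda\quad\Longrightarrow\quad\lambda_{n-1}\ge\frac\Lambda2 .
\end{equation}
Indeed, these hypotheses imply $\arccot\lambda_{n-1}\le\arctan(1/\Lambda)+1/(2\Lambda)\le\arctan(2/\Lambda)$.

If $A\ge0$ and $D^2u\ge-AI$ in $B_{2r}(x_0)$, then $u+A|x-x_0|^2/2$ is convex there. Hence
\begin{equation}\label{eq:semiconvex}
\Lip_{B_r(x_0)}u\le r^{-1}\osc_{B_{2r}(x_0)}u+3Ar .
\end{equation}

The sharp exponents come from the next lemma. Its second assertion is the H\"older estimate for $(n-1)$-convex functions \cite{TW}; we include the short barrier argument.

\begin{lemma}\label{lem:holder}
Let $n\ge3$ and $\beta=(n-2)/(n-1)$. If $\cP(D^2u)\ge\Tc$ in $B_4$ and $M=\osc_{B_4}u<\infty$, then $M\ge n/3$ and
\[
u(x)-u(z)\le M|x-z|^\beta\qquad\text{for }z\in B_2,\ |x-z|\le1 .
\]
\end{lemma}

\begin{proof}
Since $n/6<\cot(\pi/n)$, the function $n|x|^2/12$ has phase less than $\Tc$. Thus $u-n|x|^2/12$ attains its maximum over $\overline B_2$ on the boundary, and $M\ge n/3$.

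Away from $z$, the Hessian of $M|x-z|^\beta$ has an eigenvalue $s>0$ of multiplicity $n-1$ and the eigenvalue $-s/(n-1)$. Its phase is
\[
\Tc+\arctan\frac{n-1}s-(n-1)\arctan\frac1s<\Tc .
\]
Hence $u(x)-u(z)-M|x-z|^\beta$ has no local maximum in $B_1(z)\setminus\{z\}$. It is nonpositive at $z$ and on $\partial B_1(z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:holder}]
Let $x_0\in B_1$, $0<r\le1/8$ and $A=2n/\delta$. We first show that
\begin{equation}\label{eq:local}
\osc_{B_{4r}(x_0)}\theta\le\pi-\delta\ \text{ and }\ A\le Mr^{-\frac n{n-1}}
\quad\Longrightarrow\quad
\Lip_{B_r(x_0)}u\le CMr^{-\frac1{n-1}} .
\end{equation}
By Lemma~\ref{lem:holder}, the function $v(y)=r^{-2}u(x_0+ry)$ has oscillation at most
\[
M':=8Mr^{\beta-2}=8Mr^{-\frac n{n-1}}
\]
on $B_4$. Note that $A\le M'$.

On $B_{4r}(x_0)$, either $\inf\theta\ge\Tc+\delta/2$ or $\sup\theta\le n\pi/2-\delta/2$. In the first case, $D^2v\ge-AI$ by \eqref{eq:alg2}, and we apply \eqref{eq:semiconvex}. In the second case, \eqref{eq:alg1} and \eqref{eq:alg3} allow us to apply Corollary~\ref{cor:twoconvex} to $v$. In both cases $\Lip_{B_1}v\le CM'$, which proves \eqref{eq:local}.

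For Theorem~\ref{thm:main}, take $r=\frac18\min\{1,(M/A)^{(n-1)/n}\}$. Then \eqref{eq:local} gives the bound $CM\max\{1,(A/M)^{1/n}\}$ near every $x_0\in B_1$. Since $(2n)^{1/n}\le2$ and $B_1$ is convex, \eqref{eq:main} follows.

For Corollary~\ref{cor:holder}, take $r=\frac18(1+K)^{-1/\alpha}$ and $\delta=\pi/2$. The oscillation of $\theta$ on $B_{4r}(x_0)$ is at most one. By Lemma~\ref{lem:holder}, $Mr^{-n/(n-1)}\ge8n/3\ge A$. Thus \eqref{eq:local} gives \eqref{eq:holder-phase}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Choose $r\le1/8$ with $\omega(4r)\le\pi/8$, and let $x_0\in B_1$. If $|\theta(x_0)|\ge\pi/4$, we apply \eqref{eq:alg2} and \eqref{eq:semiconvex} to $u$ or $-u$ on $B_{2r}(x_0)$. Otherwise $|\theta|\le\pi/2$ on $B_{4r}(x_0)$. After rescaling, it therefore suffices to treat the case $|\theta|\le\pi/2$ in $B_4$.

In this case $\lambda_1(D^2u)\ge-1$ and $\lambda_2(D^2u)\le1$. We shall apply Proposition~\ref{prop:core} to $v=u+|x|^2$, with $A=3$ and with $M+16$ in place of $M$. Let $\Lambda=100(M+19)$ and $\kappa=1/(4\Lambda)$. Choose $s\le1/8$ with $\omega(2s)\le\kappa/2$.

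Suppose that $x\in B_{7/2}$ and $\theta(x)<-\kappa$. Then $\theta\le-\kappa/2$ on $B_{2s}(x)$. Applying \eqref{eq:alg2} and \eqref{eq:semiconvex} to $-u$, we get
\[
\Lip_{B_s(x)}v\le L_0:=M/s+3s\cot(\kappa/2)+8 .
\]
Consequently, if a function with gradient $p$ and Hessian $S$ touches $v$ from above at a point of $B_{7/2}$, then
\begin{equation}\label{eq:jets}
\lambda_1(S)\ge1,\qquad\text{and}\qquad\cP(S)\ge-\kappa\ \text{ if }|p|>L_0 .
\end{equation}
For small $\varepsilon$, the gradient and Hessian of $v^\varepsilon$ satisfy \eqref{eq:jets} wherever $v^\varepsilon$ has a second order expansion in $B_{10/3}$.

Condition \eqref{eq:jets} is not convex, so we regularize as in Lasry--Lions \cite{LL} instead of mollifying. For $0<\tau<\min\{\varepsilon,\kappa/2\}$ and $x\in\R^2$, let
\[
U(x)=\min_{|z|\le13/4}\Bigl\{v^\varepsilon(z)+\frac{|x-z|^2}{2\tau}\Bigr\}.
\]
Then $U\to v$ uniformly on $\overline B_3$ as first $\tau\to0$ and then $\varepsilon\to0$. Let $g(z)=\tau v^\varepsilon(z)+|z|^2/2$ on $\overline B_{13/4}$, and $g=+\infty$ elsewhere. This function is uniformly convex, and its Legendre transform is $g^*=|x|^2/2-\tau U$. Hence $U\in C^{1,1}(\R^2)$ and $D^2U\le I/\tau$. Also $z(x):=x-\tau DU(x)$ lies in $\overline B_{13/4}$, which gives the growth condition for admissibility.

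It remains to check \eqref{eq:structure} and a lower bound for $\lambda_1$. Let $DU$ be differentiable at $x$, and put $H=D^2U(x)$. If $\lambda_1(H)=1/\tau$, then $\lambda_1(H)\ge\Lambda$ and both are clear.

Otherwise $D^2g^*(x)=I-\tau H$ is positive definite. By Legendre duality, $g$ is finite near $z(x)$ and has a second order expansion there, with gradient $x$ and Hessian $(I-\tau H)^{-1}$. Thus $z(x)\in B_{13/4}$, and at this point $v^\varepsilon$ has gradient $DU(x)$ and Hessian $S=H(I-\tau H)^{-1}$. The eigenvalues are related by
\[
\lambda_i(H)=\frac{\lambda_i(S)}{1+\tau\lambda_i(S)},\qquad 1+\tau\lambda_i(S)>0 .
\]
By \eqref{eq:jets}, $\lambda_1(H)\ge1/(1+\tau)$. The derivative of $\arctan(\lambda/(1+t\lambda))$ with respect to $t$ lies in $[-1,0]$, so $\cP(H)\ge\cP(S)-2\tau$. If $|DU(x)|>L_0$, we conclude that
\[
\cP(H)\ge-\kappa-2\tau\ge-\frac1{2\Lambda}.
\]
Now \eqref{eq:alg4} gives \eqref{eq:structure}. Proposition~\ref{prop:core} bounds $\Lip_{B_1}v$, and hence $\Lip_{B_1}u$, in terms of $M$ and $\omega$.
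\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:regularity}]
For $n=2$, rescale a small ball around any point to $B_4$ and apply Theorem~\ref{thm:plane}. For $n\ge3$, the phase has constant sign, and we may replace $u$ by $-u$ to make it positive. We then apply Theorem~\ref{thm:main} on small balls where $\osc\theta\le\pi/2$.
\end{proof}

The same argument allows the phase of a classical solution to be slightly subcritical.

\begin{proposition}\label{prop:sub}
Let $n\ge2$ and $0<\delta\le1$. If $u\in C^2(B_4)$, $M=\osc_{B_4}u<\infty$, and
\[
\Tc-\frac1{2000(M+n/\delta)}\le\cP(D^2u)\le\frac{n\pi}2-\delta\quad\text{in }B_4,
\]
then $\sup_{B_1}|Du|\le C(M+n/\delta)$.
\end{proposition}

\begin{proof}
The lower bound gives $2\arctan\lambda_{n-1}(D^2u)\ge-\pi/2$. Hence $v=u+|x|^2$ satisfies $\lambda_{n-1}(D^2v)\ge1$, and $Ev$ is admissible. By \eqref{eq:alg3}, $\lambda_n(D^2v)\le A:=n/\delta+2$. Since
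\[
\Lambda:=100(A+M+16)\le1000(M+n/\delta),
\]
\eqref{eq:extension} and \eqref{eq:alg4} show that $Ev$ satisfies \eqref{eq:structure} with $L_0=0$. Apply Proposition~\ref{prop:core} to $v$.
\end{proof}

For $n\ge3$, the order $1/M$ cannot be improved: for small $\kappa$, the counterexamples of \cite{FLW} with constant phase $\Tc-\kappa$ have oscillation at most $C_n/\kappa$. For constant subcritical phases, small-height estimates are due to Li--Wei \cite{LW}, who found the exact threshold in dimension three.

\section{Sharpness of the estimates}

\begin{proposition}\label{prop:sharp}
Let $n\ge3$ and $0<\alpha\le1$. There are $M_0(n)$ and $c(n,\alpha)>0$ such that the following holds for all $M\ge M_0$.
\begin{enumerate}
\item For each $\delta\in(0,\pi)$, there is a smooth solution of \eqref{eq:phase} with $\osc_{B_4}u\le M$ and $\Tc\le\theta\le n\pi/2-\delta$ such that
\[
\sup_{B_1}|Du|\ge c\bigl(M+M^{1-1/n}\delta^{-1/n}\bigr).
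\]
\item For each $K\ge0$, there is a smooth solution of \eqref{eq:phase} with $\osc_{B_4}u\le M$, $\theta\ge\Tc$ and $[\theta]_{C^{0,\alpha}(B_4)}\le K$ such that
\[
\sup_{B_1}|Du|\ge cM(1+K)^{\frac1{\alpha(n-1)}}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For each $\mu\ge n$, we construct solutions with $\osc_{B_4}u\le C_n\mu$ that satisfy the lower bounds with $\mu$ in place of $M$. This suffices. The function $\mu x_1+\frac12\cot(\pi/n)|x|^2$ has constant phase $\Tc$. It settles (1) when $\cot(\delta/n)\le4\mu$, and (2) when $K$ is bounded by an absolute constant.

For the other cases, fix a smooth nondecreasing function $h$ with $h=0$ on $[0,1]$ and $h=1$ on $[2,\infty)$. Given $\delta\in(0,\pi)$ and $0<\varepsilon\le1/2$, let
\[
\psi(r)=\delta+(\pi-\delta)h(r/\varepsilon),\qquad\theta(x)=\frac{n\pi}2-\psi(|x|).
\]
Then $\Tc\le\theta\le n\pi/2-\delta$, and $[\theta]_{C^{0,\alpha}}\le C_0\varepsilon^{-\alpha}$ with $C_0$ absolute.

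We seek a radial solution with $u'(r)=rs(r)$. Its Hessian has the eigenvalue $s$ with multiplicity $n-1$ and the eigenvalue $s+rs'$. With $\gamma=\arccot s$, equation \eqref{eq:phase} becomes
\begin{equation}\label{eq:ode}
rs'=\cot\bigl(\psi-(n-1)\gamma\bigr)-\cot\gamma .
\end{equation}
Take $s=s_0:=\cot(\delta/n)$ on $[0,\varepsilon]$. In the region $\delta/n\le\gamma\le\psi/n$, the right side of \eqref{eq:ode} is smooth and nonpositive, and it vanishes where $\gamma=\psi/n$. Since $\psi$ is nondecreasing, the solution exists for all $r$ and stays in this region. In particular, $0<s\le s_0$.

The function $(n-1)^{-1}\cot\gamma-\cot((n-1)\gamma)$ is bounded on $(0,\pi/n]$. For $r\ge2\varepsilon$, where $\psi=\pi$, we therefore have $rs'\le-\frac n{n-1}s+C_n$. Hence
\[
s(r)\le s_0(2\varepsilon/r)^{\frac n{n-1}}+C_n\qquad\text{for all }r>0 .
\]
Because $n\ge3$, we can integrate $rs(r)$ over $(0,4)$ to obtain
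\[
\osc_{B_4}u\le C_n\bigl(1+s_0\varepsilon^{\frac n{n-1}}\bigr).
\]
Now impose the relation $s_0\varepsilon^{n/(n-1)}=\mu$. Then $\osc_{B_4}u\le C_n\mu$, while
\[
u'(\varepsilon)=s_0\varepsilon=\mu^{1-1/n}s_0^{1/n}=\mu\,\varepsilon^{-\frac1{n-1}} .
\]

For (1), $\delta$ is given and $s_0\ge\max\{4\mu,1/\delta\}$, so the relation determines $\varepsilon\le1/2$. For (2) with $K\ge2C_0$, take $\varepsilon=(C_0/K)^{1/\alpha}$. The relation then determines $s_0>\cot(\pi/n)$, and hence $\delta\in(0,\pi)$. In both cases $u'(\varepsilon)$ has the required size.
\end{proof}

The phases in this construction are bounded in $W^{1,n}(B_4)$ independently of $\varepsilon$. Thus for $n\ge3$ there is no gradient estimate in terms of $M$ and $\|\theta\|_{W^{1,n}}$. For every $q>n$, Corollary~\ref{cor:holder} gives one in terms of $M$ and $\|\theta\|_{W^{1,q}}$.

Finally, we show that Corollary~\ref{cor:regularity} is optimal, using a corner of the kind that appears in Bhattacharya--Ogden \cite{BO}. Let $n\ge2$ and $0<\alpha<1$, and choose $b$ with $(n-1)\arctan b=\Tc$. Writing $x=(x_1,x')$, set
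\[
u=|x_1|+\frac{|x_1|^{2-\alpha}}{(2-\alpha)(1-\alpha)}+\frac b2|x'|^2,\qquad
\theta=\Tc+\arccot\bigl(|x_1|^\alpha\bigr).
\]
Then $\theta\in C^{0,\alpha}$ and $\Tc<\theta<n\pi/2$. The equation holds classically for $x_1\ne0$. On $\{x_1=0\}$, no $C^2$ function touches $u$ from above. If $\phi$ touches $u$ from below there, then $D^2_{x'}\phi\le bI$. By interlacing, $\lambda_2(D^2\phi)\le b$, so $\cP(D^2\phi)<\Tc+\pi/2=\theta$. Hence $u$ is a viscosity solution that is not $C^1$.

\end{document}
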